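\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\La}{\Lambda}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\mo}{mo}
\DeclareMathOperator{\dist}{dist}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Uniqueness with measure data]{Uniqueness results for singular parabolic equations of $p$-Laplace type with general measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper deals with the problem
$$(P)\qquad\left\{\begin{array}{rcll}
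u_t-\Div a(x,t,\n u)&=&\mu&\hbox{ in }\Om_T\equiv\Om\times(0,T),\\
u&=&0&\hbox{ on }\partial\Om\times(0,T),\\
u(\cdot,0)&=&u_0&\hbox{ in }\Om,
\end{array}\right.$$
where $\Om\subset\R^N$, $N\ge2$, is a bounded Lipschitz domain, $a$ is a strongly monotone field of $p$-Laplace type with measurable coefficients, $\frac{2N}{N+1}<p<2$, and $\mu$, $u_0$ are arbitrary finite signed measures.

We prove that the solution of $(P)$ obtained by approximation does not depend on the approximating sequence, and that it satisfies the comparison and $L^1$-contraction principles. As a consequence, renormalized solutions are unique, with no capacity condition on $\mu$.
\end{abstract}

\maketitle

\section{Introduction}
Our subject is the uniqueness of solutions to the problem
\begin{equation}\label{P}
\left\{\begin{array}{rcll}
u_t-\Div a(x,t,\n u)&=&\mu&\hbox{ in }\Om_T\equiv\Om\times(0,T),\\
u&=&0&\hbox{ on }\partial\Om\times(0,T),\\
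u(\cdot,0)&=&u_0&\hbox{ in }\Om,
\end{array}\right.
\end{equation}
where $\Om\subset\R^N$, $N\ge2$, is a bounded Lipschitz domain and $\mu$, $u_0$ are finite signed Radon measures on $\Om_T$ and $\Om$. The model field is $a=|\xi|^{p-2}\xi$, but $a$ need not be homogeneous in $\xi$ or continuous in $(x,t)$. We assume throughout that
\begin{equation}\label{range}
\frac{2N}{N+1}<p<2 .
\end{equation}
These are all the singular exponents for which one can expect every measure to be admissible. For $p\le\frac{2N}{N+1}$ the model equation has no solution starting from a Dirac mass, see \cite{DH}.

Existence by approximation goes back to \cite{BG} and \cite{BDGO}. Distributional solutions are not unique even for linear operators, so a smaller class has to be used. For $L^1$ data, uniqueness of approximable, renormalized and entropy solutions is proved in \cite{Da}, \cite{BM} and \cite{Pr}. The best general result known to us is that of Droniou, Porretta and Prignet \cite{DPP}, see also \cite{PPP}. It requires that $u_0\in L^1(\Om)$ and that $\mu$ does not charge sets of zero parabolic $p$-capacity. For a general $\mu$, renormalized solutions were constructed by Petitta \cite{Pe}. Their stability was proved by Bidaut-V\'eron and Nguyen \cite{BVN}, who record uniqueness as an open problem.

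Some singular data have been treated in related situations. We mention \cite{KV} for the fundamental solution of the $p$-Laplace equation, \cite{Pi} for the porous medium equation with an initial measure, \cite{BBS} for certain systems with linear growth, and \cite{DMOP} for comparable solutions of the stationary problem.

We solve the uniqueness problem for \eqref{P} in the range \eqref{range}, with no restriction on the sign or the concentration of the data. The degenerate case $p>2$ is not settled here, see Remark \ref{rem}.

Our notion of solution follows the work of Abdellaoui, Peral and Walias \cite{APW} on the existence of solutions for porous media and fast diffusion equations with a gradient term. They regard the right hand side only as a bounded sequence in $L^1$, and obtain a {\it reachable solution} through the a.e.\ convergence of the gradients. Then they use test functions of the form $\varrho/(u_n+\frac1n)^\delta$ to prove that little energy is located near the level set $\{u=0\}$. We prove an estimate with a similar purpose near the coincidence set of two solutions.

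The difficulty can be described formally as follows.

{\it If $u$ and $v$ have the same data and $w=u-v$, then
$$\gamma_s=\partial_t(w-s)_+-\Div\big(\chi_{\{w>s\}}(a(\n u)-a(\n v))\big)$$
is a measure, and uniqueness follows from $\gamma_s\le0$. The function $(w-s)_-$ produces the same measure. Hence a positive part of $\gamma_s$ would feed the two phases $\{w>s\}$ and $\{w<s\}$ at the same points.}

We exclude this possibility in four steps.
\begin{enumerate}
\item The a.e.\ convergence of the gradients gives $\gamma_s\le\La$, where $\La$ is the limit of the absolute values of the approximate data. We classify points by the $N$-dimensional parabolic density of $\La$.
\item Where the density is zero, a De Giorgi iteration shows that $\gamma_s$ is of higher order than $\La$, except for at most one level $s$.
\item Where the density is positive, we rescale. We show that $\gamma_s$ is small if the two phases can be separated by a function with small spatial gradient. For finite density such a function is easy to find.
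\item For infinite density we build it from two estimates near level sets. The main one is global, and its cut-off is a function of the solution itself.
\end{enumerate}
Several classical ideas also enter. The measures $\gamma_s$ are nonlinear versions of those in Kato's inequality for measures \cite{BP}. The iteration in the second step is in the spirit of \cite{KM}, and the logarithmic cut-off functions are in the spirit of \cite{Mo}.

Section 2 contains the definition of reachable solution and the compactness results. The local estimates are proved in Section 3, and the estimates near level sets in Section 4. The main result is Theorem \ref{main}, in Section 5. In Section 6 we prove that every renormalized solution is reachable, and therefore unique. This is Theorem \ref{renorm}.

Apart from standard facts on monotone operators, compactness and coverings, the only outside result that we need is the interior regularity theorem of DiBenedetto. It is stated where it is used.

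\section{Some results for reachable solutions with measure data}
We assume that $a$ is a Carath\'eodory field with $a(x,t,0)=0$, and we write $a(\xi)$ for $a(x,t,\xi)$. For some $L\ge1$ and all $\xi\ne\xi'$,
$$
(A)\quad\left\{\begin{array}{l}
(a(\xi)-a(\xi'))\cdot(\xi-\xi')\ge L^{-1}(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\\[3pt]
|a(\xi)-a(\xi')|\le L(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|.
\end{array}\right.
$$
For $t\le0$ we put $a=|\xi|^{p-2}\xi$, enlarging $L$ if necessary. If $X=a(\xi)-a(\xi')$, $D=X\cdot(\xi-\xi')$ and $G=|\xi|+|\xi'|$, then $(A)$ gives
\begin{equation}\label{alg}
|X|^{p'}\le CD,\qquad |\xi-\xi'|\le CD^{\frac12}G^{\frac{2-p}2},\qquad |X|G+G^{p-1}|\xi-\xi'|\le CD^{\frac12}G^{\frac p2}.
\end{equation}
By \eqref{range} we have $\frac43<p<2$ and $N(2-p)<p$. So we can fix $\beta\in(0,p-1)$ such that
\begin{equation}\label{exp}
\tau:=\frac p{2+\beta}>\max\{p-1,2-p\},\qquad q:=p-1-\beta+\frac pN>1 .
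\end{equation}
In particular $(1+\beta)(p-1)<1$. Put $\ell=1-\frac{1+\beta}p$ and $p^*=\frac{Np}{N-p}$. For $\psi>0$, the inequalities of Young and H\"older give
\begin{equation}\label{YH}
|\xi|^\tau\le\frac{|\xi|^p}{\psi^{1+\beta}}+\psi,\qquad
\int_E\psi^q\,dx\le\Big(\int_E\psi^{\ell p^*}dx\Big)^{\frac p{p^*}}\Big(\int_E\psi\,dx\Big)^{\frac pN}.
\end{equation}
We use the notation $T_k(s)=\max\{-k,\min\{s,k\}\}$, $\Phi_k(s)=\int_0^sT_k$, and
$$V=L^p(0,T;W^{1,p}_0(\Om)),\qquad \U=\Om\times(-\infty,T).$$
Functions on $\Om_T$ are extended by zero.

\subsection{The notion of solution}
Let $\M$ be the space of finite signed Radon measures on $\Om\times[0,T)$. We collect the data of \eqref{P} in $\bar\mu=\mu+u_0\otimes\delta_{t=0}\in\M$. The equation and the initial condition then read
\begin{equation}\label{distr}
u_t-\Div a(\n u)=\bar\mu\quad\hbox{in }\mathcal D'(\U).
\end{equation}
A sequence $\{\nu_n\}\subset\M$ is called {\it tight} if it is bounded in total variation and
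$$\sup_n|\nu_n|(\{\dist(x,\partial\Om)<d\})\to0\quad\hbox{as }d\to0.$$

For $f\in L^\infty(\Om_T)$ there is a unique weak solution $S(f)\in V$, with $S(f)_t\in V'$, of \eqref{P} with $\mu=f$ and $u_0=0$, see \cite{Li}. It is bounded.

\begin{Definition}\label{def}
A function $u$ is a reachable solution with datum $\bar\mu\in\M$ if there is a tight sequence $\{f_n\}\subset L^\infty(\Om_T)$ such that $f_n\to\bar\mu$ in $\mathcal D'(\U)$ and $S(f_n)\to u$ a.e.
\end{Definition}

This is the notion of \cite{DM} and \cite{APW}, adapted to our operator. Approximating $\mu$ and $u_0$ separately leads to the same solutions, by Proposition \ref{flex}. We do not ask that $f_n^\pm\to\bar\mu^\pm$.

Approximating sequences always exist. Let $0\le\eta_d\le1$ be smooth, with $|\n\eta_d|\le C/d$, equal to $0$ where $\dist(x,\partial\Om)\le d$ and to $1$ where $\dist(x,\partial\Om)\ge2d$. A {\it regularization of size $\e$} of $\nu\in\M$ is the restriction to $\Om_T$ of $(\eta_d\nu)*\rho$, where $d\le\e$ and $\rho$ is a smooth probability density supported in $\{|x|<d/2,\ 0<t<\e\}$. If $\{\nu_n\}$ is tight and $f_n$ is a regularization of $\nu_n$ of size $\e_n\to0$, then $\{f_n\}$ is tight and $f_n-\nu_n\to0$ in $\mathcal D'(\U)$.

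\subsection{A priori estimates and convergence of the gradients}
The next result is essentially known, see \cite{BDGO} and \cite[Section 2]{APW}. We include the proof in order to cover the whole range \eqref{range}. As usual, $\n u$ is defined by $\n u=\n T_k(u)$ on $\{|u|<k\}$.

\begin{Proposition}\label{comp}
Let $u_n=S(f_n)$ with $\|f_n\|_{L^1}\le M$. Then
\begin{equation}\label{basic}
\sup_t\int_\Om|u_n|\,dx\le M,\qquad\iint|\n T_k(u_n)|^p\le LMk,\qquad\iint_{\Om_T}\big(|u_n|^q+|\n u_n|^\tau\big)\le C.
\end{equation}
Along a subsequence, $u_n\to u$ and $\n u_n\to\n u$ a.e., where $T_k(u)\in V$ for all $k$. Moreover $u_n\to u$ and $a(\n u_n)\to a(\n u)$ in $L^1(\Om_T)$.
\end{Proposition}

\begin{proof}
Testing the difference of two equations with $T_k(u_n-u_m)$, we get
\begin{multline}\label{trunc}
\int_\Om\Phi_k(u_n-u_m)(t)\,dx+\int_0^t\!\!\int_{\{|u_n-u_m|<k\}}(a(\n u_n)-a(\n u_m))\cdot\n(u_n-u_m)\\
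\le k\|f_n-f_m\|_{L^1}.
\end{multline}
With $0$ in place of $u_m$ and $f_m$, this gives the first two bounds. A sum over dyadic values of $k$ then bounds $\iint|\n u_n|^p(1+|u_n|)^{-1-\beta}$. Thus $(1+|u_n|)^\ell-1$ is bounded in $V$. The third bound follows from Sobolev's inequality and \eqref{YH}.

Let $F$ be smooth, with $F(0)=0$ and $F'$ compactly supported. Then $F(u_n)$ is bounded in $V$ and $F(u_n)_t$ is bounded in $V'+L^1(\Om_T)$. By \cite[Corollary 4]{Si}, $F(u_n)$ is relatively compact in $L^1$. Together with \eqref{basic}, this gives a subsequence with $u_n\to u$ a.e.\ and in $L^1$, and $T_k(u_n)\rightharpoonup T_k(u)$ in $V$.

By $(A)$, \eqref{basic} and \eqref{trunc}, for all $\e,R,k>0$,
$$|\{|\n u_n-\n u_m|>\e\}|\le CR^{-\tau}+|\{|u_n-u_m|\ge k\}|+CkR^{2-p}\e^{-2}.$$
Choosing $R$ large and then $k$ small, we see that $\{\n u_n\}$ is a Cauchy sequence in measure. Its limit is $\n u$ by the weak convergence of the truncations. Since $\tau>p-1$, the fluxes converge in $L^1$.
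\end{proof}

Hence reachable solutions exist for every $\bar\mu\in\M$, and they satisfy \eqref{distr}.

\subsection{The measures associated with two solutions}\label{two}
From now until Step 2 of the proof of Theorem \ref{main}, $u$ and $v$ are two reachable solutions with the same datum. Let $u_n=S(f_n)$ and $v_n=S(g_n)$ be their approximations. Put $\La_n=|f_n|+|g_n|$ and $M=\sup_n\|\La_n\|_{L^1}$. Passing to a subsequence, the conclusions of Proposition \ref{comp} hold for both sequences, and $\La_n\to\La$ weakly-$*$ on $\overline\Om\times[0,T]$. By tightness,
\begin{equation}\label{bdry}
\La(\partial\Om\times[0,T])=0.
\end{equation}
We write
$$w=u-v,\quad\n w=\n u-\n v,\quad X=a(\n u)-a(\n v),\quad D=X\cdot\n w,\quad G=|\n u|+|\n v|,$$
and we define $w_n,X_n,D_n,G_n$ in the same way. Then
\begin{equation}\label{weq}
w_t=\Div X\ \hbox{ in }\mathcal D'(\U),\qquad\iint_{\{|w_n|<k\}}D_n\le Mk,\qquad\iint_{\{|w|<k\}}D\le Mk .
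\end{equation}
The gradients $\n u$, $\n v$, $\n w$ vanish a.e.\ on each level set of $u$, $v$, $w$, respectively.

Let $\zeta$ be Lipschitz and piecewise $C^1$, with $\zeta'$ compactly supported. By \eqref{alg}, \eqref{weq} and $\tau>2-p$, the sequence $\n\zeta(w_n)$ is equi-integrable. Thus $\zeta(w)\in L^1(0,T;W^{1,1}(\Om))$, $\n\zeta(w)=\zeta'(w)\n w$, and for every measurable set $E$,
\begin{equation}\label{CS}
\iint_E|\n\zeta(w)|\le C\Big(\iint_E\zeta'(w)^2D\Big)^{\frac12}\Big(\iint_EG^{2-p}\Big)^{\frac12}.
\end{equation}

Let $y$ be one of the functions $\pm u-s$, $\pm v-s$, $\pm w-s$, with $s\in\R$. Its {\it flux} $A$ is $\pm a(\n u)$, $\pm a(\n v)$, $\pm X$, respectively, and $y_n,A_n$ denote the corresponding approximations. In all cases
\begin{equation}\label{flux}
|\partial_ty_n-\Div A_n|\le\La_n,\qquad|A_n|^{p'}\le CA_n\cdot\n y_n .
\end{equation}
We define
$$\Gamma[y]=\partial_ty_+-\Div(A\chi_{\{y>0\}}),\qquad\gamma_s=\Gamma[w-s].$$

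\begin{Lemma}\label{kato}
In $\U$ we have $\Gamma[y]\le\La$, so that $\Gamma[y]$ is a Radon measure, and $\gamma_s=\Gamma[s-w]$. If $s>0$, then $\gamma_s\le\La$ in the whole of $\R^N\times(-\infty,T)$.
\end{Lemma}

\begin{proof}
Test the equation of $y_n$ with $\e^{-1}T_\e((y_n)_+)\phi$, where $0\le\phi\in C_c^\infty(\U)$, and drop the nonnegative term. Let $\e\to0$ and then $n\to\infty$. The fluxes pass to the limit because $A=0$ a.e.\ on $\{y=0\}$. If $y=w-s$ with $s>0$, the test function is admissible even when $\phi$ does not vanish on $\partial\Om$. The identity follows from \eqref{weq}.
\end{proof}

\section{Some local estimates}
Let $B_r=[-r,r]^N$. For $z=(x_0,t_0)$ and $k>0$ we set
$$Q^k_r(z)=z+B_r\times[-k^{2-p}r^p,k^{2-p}r^p],\qquad Q_r(z)=Q^1_r(z),\qquad Q_r=Q_r(0).$$
The mean oscillation of $u$ on $Q$ is $\mo(u,Q)=\inf_c|Q|^{-1}\iint_Q|u-c|$.

To {\it rescale at $Q_r^k(z)$} means the following. We replace $u$ by $k^{-1}u(x_0+rx,t_0+k^{2-p}r^pt)$, and likewise $v,u_n,v_n$. We replace $a(\xi)$ by $(r/k)^{p-1}a(k\xi/r)$, and every measure by its image divided by $kr^N$. The equations and $(A)$ are preserved. The measure $\gamma_s$ becomes $\gamma_{s/k}$, and $k^{-1}D\,dx\,dt$ becomes $D\,dx\,dt$.

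The lemmas of this section are stated for rescaled functions, for which we keep the same letters. The cylinders involved are assumed to correspond to subsets of $\U$. Unless otherwise indicated, the constants in these lemmas depend only on $N,p,L$.

\subsection{Energy and oscillation}
\begin{Lemma}\label{energy}
Let $y$ and $A$ be as in Section \ref{two}, let $1\le\rho<R\le8$, and put $Y=\iint_{Q_R}y_++\La(Q_R)$. Then
\begin{equation}\label{en1}
\operatorname*{ess\,sup}_{|t|<\rho^p}\int_{B_\rho}\min\{y_+,y_+^2\}\,dx+\iint_{Q_\rho\cap\{y>0\}}\frac{A\cdot\n y}{(1+y)^{1+\beta}}\le\frac{CY}{(R-\rho)^2}.
\end{equation}
If $y=\pm u-s$ or $y=\pm v-s$, and $0<b\le1$, then also
\begin{equation}\label{en2}
\iint_{Q_\rho\cap\{y>b\}}(1+y)^q\le C\big(b(R-\rho)\big)^{-8}\,Y^{1+\frac pN}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $\omega(s)=1-(1+s_+)^{-\beta}$. Its primitive is comparable to $\min\{s_+,s_+^2\}$. Test the equation of $y_n$ with $\omega(y_n)\phi^p$, where $\phi$ is a cut-off between $Q_\rho$ and $Q_R$. By \eqref{flux} and Young's inequality,
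$$p|A_n|\omega(y_n)\phi^{p-1}|\n\phi|\le\tfrac12\omega'(y_n)A_n\cdot\n y_n\,\phi^p+C\omega(y_n)^p\big(1+(y_n)_+\big)^{(1+\beta)(p-1)}|\n\phi|^p .$$
The last term is at most $C(y_n)_+|\n\phi|^p$. This proves \eqref{en1} for $y_n$, and Fatou's lemma gives it for $y$.

For \eqref{en2}, put $\rho'=(\rho+R)/2$, let $\eta$ be a cut-off between $B_\rho$ and $B_{\rho'}$, and set
$$F=\min\{1,(2y/b-1)_+\}(1+y_+)^\ell\,\eta.$$
Now $A\cdot\n y\ge|\n y|^p/L$ and $\ell p\le1$. So \eqref{en1} on $Q_{\rho'}$ gives
$$\iint_{Q_{\rho'}}|\n F|^p+\operatorname*{ess\,sup}_{|t|<\rho^p}\int_{B_\rho\cap\{y>b\}}(1+y)\,dx\le C\big(b(R-\rho)\big)^{-4}Y.$$
We conclude by Sobolev's inequality and \eqref{YH} with $E=B_\rho\cap\{y(\cdot,t)>b\}$.
\end{proof}

We recall the following result, see \cite[Chapter V, Theorem 5.1, and Chapter IV, Theorem 1.1]{DiB}.

{\it Assume \eqref{range}. Let $h$ be a bounded weak solution of $h_t=\Div a(\n h)$ in the interior of $Q_1$, with $\iint_{Q_1}|h|\le H$. Then $\operatorname{ess\,osc}_{Q_\rho}h\le C\rho^\alpha$ for $\rho\le\frac14$, where $C$ and $\alpha>0$ depend only on $N,p,L,H$.}

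\begin{Lemma}\label{decay}
If $\mo(u,Q_1)\le1$ and $\La(Q_1)\le1$, then
$$\mo(u,Q_\rho)\le C\rho^\alpha+C\rho^{-N}\La(Q_1)\qquad\hbox{for }0<\rho\le\tfrac14.$$
\end{Lemma}

\begin{proof}
Let $h_n$ solve the homogeneous equation in $Q_1$, with $h_n=u_n$ on the parabolic boundary. It is bounded. As in \eqref{trunc}, $\|(u_n-h_n)(t)\|_{L^1(B_1)}\le\La_n(Q_1)$ for all $t$. Hence, for a suitable constant $c$ and large $n$, we have $\iint_{Q_1}|h_n-c|\le C(N)$. We apply the result above to $h_n-c$ and let $n\to\infty$. Since $Q_1$ is closed, $\limsup_n\La_n(Q_1)\le\La(Q_1)$.
\end{proof}

The next statement refers to the original, unscaled functions. It also holds for $v$.

\begin{Corollary}\label{bmo}
There are $\delta\in(0,1)$ and $C_0$, depending only on $N,p,L$, with the following property. Given a compact set $K\subset\U$, there is $d>0$ such that, with $R_k=d\,k^{(p-2)/p}$, the following holds uniformly for $z\in K$.
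\begin{enumerate}
\item If $k$ is large, $r\le R_k$, and $\La(Q^k_\rho(z))\le\delta k\rho^N$ for all $\rho\ge r$, then $\mo(u,Q^k_r(z))\le C_0k$.
\item If $\La(Q_r(z))\le Hr^N$ for all $r>0$, then $\mo(u,Q_r(z))\le C$ for $r\le r_0$, where $C$ and $r_0>0$ depend also on $H,K,M$. If in addition $\La(Q_r(z))=o(r^N)$ at a point $z$, then $\mo(u,Q_r(z))\to0$ as $r\to0$ at that point.
\end{enumerate}
\end{Corollary}

\begin{proof}
With $C$ from Lemma \ref{decay}, fix $\vartheta\le\frac14$ and then $\delta$ so that $C\vartheta^\alpha+C\vartheta^{-N}\delta\le1$. The cylinder $Q^k_{R_k}(z)$ has time length $2d^p$. It lies in $\U$ if $d$ is small and $k$ is large. By \eqref{range},
\begin{equation}\label{Rk}
kR_k^N\to\infty\quad\hbox{as }k\to\infty.
\end{equation}
Hence $\mo(u,Q^k_{R_k}(z))\le MR_k^{-N}\le k$ for large $k$. By Lemma \ref{decay} and induction,
\begin{equation}\label{ind}
\mo(u,Q^k_{\vartheta^iR_k}(z))\le k\quad\hbox{whenever }\vartheta^iR_k\ge r .
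\end{equation}
This gives (1) with $C_0=\vartheta^{-N-p}$.

For $k\ge1$ we have $Q_r(z)\subset Q_r^k(z)\subset Q_{k^{(2-p)/p}r}(z)$. In case (2), fix a large $k$ with $Hk^{N(2-p)/p}\le\delta k$. Then (1) applies to every $r\le R_k$, and $\mo(u,Q_r(z))\le k^{2-p}\mo(u,Q_r^k(z))$. For the last assertion fix $\rho_0\le\frac14$. Write each small $r$ as $\rho\,\vartheta^iR_k$ with $\vartheta\rho_0<\rho\le\rho_0$. By \eqref{ind} and Lemma \ref{decay}, $\limsup_{r\to0}\mo(u,Q^k_r(z))\le Ck\rho_0^\alpha$. Now let $\rho_0\to0$.
\end{proof}

\subsection{Two smallness criteria}
Put $\sigma=\tau/(p-1)>1$. We fix a smooth function $\varphi(x,t)=\eta(x)\psi(t)$, with $0\le\eta,\psi\le1$, equal to $1$ on $Q_1$ and supported in the interior of $Q_2$. Replacing $\eta$ by a high power of itself, we may assume that $|\n\eta|^{\sigma'}\le C\eta$.

\begin{Lemma}\label{super}
For each $b\in(0,1]$ there are $\e_b,C_b>0$ with the following property. If $\lambda:=\La(Q_8)\le1$ and the constants $c_1,c_2,s$ satisfy
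$$\iint_{Q_8}\big(|u-c_1|+|v-c_2|\big)\le\e_b,\qquad|c_1-c_2-s|\ge4b,$$
then $|\langle\gamma_s,\varphi\rangle|\le C_b\lambda^{1+\frac1N}$.
\end{Lemma}

\begin{proof}
Let $y$ be $\pm(u-c_1)$ or $\pm(v-c_2)$. Put $\rho_i=4+2^{2-i}$ and
$$Y_i=\iint_{Q_{\rho_i}}\big(y-b(1-2^{-i})\big)_+.$$
This sequence is nonincreasing, and \eqref{en2} gives $Y_{i+1}\le C_b2^{16i}(Y_i+\lambda)^{1+p/N}$. If $Y_i>\lambda$ for all $i$, then $Y_{i+1}\le4C_b2^{16i}Y_i^{1+p/N}$, and so $Y_i\to0$ provided $\e_b$ is small. In every case we obtain $\iint_{Q_4}(y-b)_+\le\lambda$. One more application of \eqref{en2}, to $y-b$, yields
\begin{equation}\label{sup1}
\iint_{Q_3\cap\{y>2b\}}(1+y)\le C_b\lambda^{1+\frac pN}.
\end{equation}

Since $\gamma_s=\Gamma[w-s]=\Gamma[s-w]$, we may assume by symmetry that $c_1-c_2-s\le-4b$. Then $w-s\le|u-c_1|+|v-c_2|-4b$, and \eqref{sup1} gives
$$Z:=\iint_{Q_3\cap\{w>s\}}(1+w-s)\le C_b\lambda^{1+\frac pN}.$$
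By H\"older's inequality, \eqref{alg}, and \eqref{en1} for $w-s$,
$$\iint_{Q_2\cap\{w>s\}}|X|\le C\Big(\iint_{Q_2\cap\{w>s\}}\frac D{(1+w-s)^{1+\beta}}\Big)^{\frac1{p'}}Z^{\frac1p}\le C(Z+\lambda)^{\frac1{p'}}Z^{\frac1p}\le C_b\lambda^{1+\frac1N}.$$
The conclusion follows from the definition of $\gamma_s$.
\end{proof}

In the second criterion the oscillation need not be small. The separating function $\phi$ is not required to have any regularity in time.

\begin{Lemma}\label{phase}
Assume that $\La(Q_8)$, $\mo(u,Q_8)$ and $\mo(v,Q_8)$ are at most $C_1$. Then
\begin{equation}\label{Gb}
\iint_{Q_4}\big(G^\tau+G^{2-p}+|X|^\sigma\big)\le C .
\end{equation}
Let $s\in\R$ and $0<\e<1$. Suppose that some $\phi\in L^1(-2^p,2^p;W^{1,1}(B_2))$ satisfies
$$\phi=1\hbox{ on }\{w>s+\e\},\qquad\phi=0\hbox{ on }\{w<s-\e\},\qquad\iint_{Q_2}|\n\phi|\le\e .$$
Then $|\langle\gamma_s,\varphi\rangle|\le C\e^\kappa$. Here $C$ and $\kappa>0$ depend only on $N,p,L,C_1$.
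\end{Lemma}

\begin{proof}
Let $c_1,c_2$ realize the two mean oscillations. Put $y=w-s$ and $c=c_1-c_2-s$. Lemma \ref{energy}, applied to $\pm(u-c_1)$ and $\pm(v-c_2)$, and \eqref{YH} give \eqref{Gb} and
\begin{equation}\label{yq}
\iint_{Q_4}|y-c|^q\le C .
\end{equation}
Test the equation of $w_n$ with $T_b(w_n-s)$ times a cut-off between $Q_2$ and $Q_4$. In the term with the time derivative of the cut-off we may subtract the constant $\Phi_b(c)$, and $|\Phi_b(y)-\Phi_b(c)|\le b|y-c|$. In the limit we find
\begin{equation}\label{layer}
\iint_{Q_2\cap\{|y|<b\}}|X|^{p'}\le C\iint_{Q_2\cap\{|y|<b\}}D\le Cb\qquad\hbox{for all }b>0 .
\end{equation}

Define $m_\pm(t)=\int y_\pm\eta\,dx$ and $I=\int_{-2^p}^{2^p}\min\{m_+,m_-\}\,dt$.

{\it Claim.} $I\le C\e^{1/q'}$.

If $c<0$, then $y_+\le|y-c|\chi_{\{|y-c|>|c|\}}$. If $c>0$, the same holds for $y_-$. So \eqref{yq} gives $I\le C|c|^{1-q}$, which proves the claim when $|c|\ge\e^{-1/q}$.

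Assume now that $|c|<\e^{-1/q}$. By Poincar\'e's inequality, for a.e.\ $t$ one of the two sets $B_2\cap\{y(\cdot,t)>\e\}$ and $B_2\cap\{y(\cdot,t)<-\e\}$ has measure at most $C\int_{B_2}|\n\phi|\,dx$. Taking the smaller one at each time, we obtain $E\subset Q_2$ with $|E|\le C\e$ and
$$I\le C\e+\iint_E|y|\le C\e+C\e^{1/q'}+C|c|\e.$$
The claim follows.

By \eqref{weq}, $m=m_+-m_-$ is absolutely continuous, with $m'=-\int X\cdot\n\eta\,dx$. Hence $\max\{m,0\}$ has derivative $m'\chi_{\{m>0\}}$. Since $m_+=\max\{m,0\}+\min\{m_+,m_-\}$, we get
\begin{equation}\label{id}
\langle\gamma_s,\varphi\rangle=-\int\psi'\min\{m_+,m_-\}\,dt+\iint\psi\,\big(\chi_{\{y>0\}}-\chi_{\{m(t)>0\}}\big)X\cdot\n\eta .
\end{equation}
Let $Z\subset Q_2$ be the set where the two characteristic functions differ. Then $\iint_Z|y|\eta=I$. We split $Z$ according to whether $|y|<b$ or not. By \eqref{layer}, \eqref{Gb} and $|\n\eta|^{\sigma'}\le C\eta$,
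$$\iint_Z|X||\n\eta|\le Cb^{\frac1{p'}}+C\Big(\iint_{Z\cap\{|y|\ge b\}}\eta\Big)^{\frac1{\sigma'}}\le Cb^{\frac1{p'}}+C(I/b)^{\frac1{\sigma'}}.$$
Taking $b=\e^{1/(2q')}$ and using \eqref{id}, we conclude.
\end{proof}

\section{The energy near a level set}
\subsection{The coincidence set}
By \eqref{weq}, the integral of $D$ over $\{0<w<l\}$ is at most of order $l$. We show that, where $|u|$ is large, it is quadratic in $l$ up to a small error. A cut-off $\eta(x)$ would produce the term $G^{p-2}|\n\eta|^2$, which need not be integrable. A cut-off depending on $u$ produces $G^p$ instead, and this is controlled by \eqref{basic}.

\begin{Proposition}\label{coin}
There are $C=C(N,p,L,M)$ and a function $\epsilon(h)$, tending to $0$ as $h\to\infty$, such that
\begin{equation}\label{key}
\iint_{\{1<w<l,\ |u|>h\}}D\le C\,\frac{l^2}h+l\,\epsilon(h)\qquad\hbox{for all }1\le l\le h .
\end{equation}
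\end{Proposition}

\begin{proof}
For a Borel set $J\subset[0,\infty)$ define
$$\pi_n(J)=\iint_{\Om_T\cap\{|u_n|\in J\}}\big(\La_n+D_n\chi_{\{0<w_n<1\}}\big).$$
By \eqref{weq} these measures have mass at most $2M$. Along a subsequence they converge vaguely on $[0,\infty)$ to a finite measure $\pi$.

Let $h'>h$. Choose a smooth even function $0\le H\le1$, equal to $1$ on $[h,h']$, vanishing on $[0,h/2]$ and on $[2h',\infty)$, and such that $H'(s)^2+|H''(s)|\le Cs^{-2}$. Put
$$\Psi(s)=\int_s^\infty\min\Big\{r_+,\frac{(2l-r)_+}{2l-1}\Big\}\,dr .$$
Then $0\le\Psi\le l$ and $|\Psi'|\le\chi_{(0,2l)}$. Moreover $\Psi''=-1$ on $(0,1)$, $\Psi''\ge\frac1{2l}$ on $(1,2l)$, and $\Psi''=0$ elsewhere.

We test the equation of $w_n$ with $\Psi'(w_n)H^2(u_n)$ and the equation of $u_n$ with $\Psi(w_n)(H^2)'(u_n)$, and we add the results. The time terms give $\int_\Om\Psi(w_n)H^2(u_n)\,dx$ at $t=T$, which is nonnegative. Omitting the arguments, we obtain
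\begin{align*}
\iint\Psi''H^2D_n\le{}&\iint|\Psi'|\,|(H^2)'|\big(|X_n||\n u_n|+|a(\n u_n)||\n w_n|\big)\\
&+L\iint\Psi\,|(H^2)''|\,|\n u_n|^p+\iint\La_n\big(|\Psi'|H^2+\Psi|(H^2)'|\big).
\end{align*}
Write $P_n=\pi_n([h/2,2h'])$. Since $l\le h$, the last integral is at most $CP_n$. The derivatives of $H$ are supported where $h/2\le|u_n|\le h$ or $h'\le|u_n|\le2h'$. Hence, by \eqref{basic}, the second term on the right is at most $Cl/h$. By \eqref{alg} and Young's inequality, the first one is at most
$$\frac1{4l}\iint_{\{0<w_n<2l\}}H^2D_n+Cl\iint_{\{0<w_n<2l\}}H'(u_n)^2G_n^p .$$
Where the last integrand is nonzero we have $|v_n|\le5|u_n|$. So \eqref{basic}, for both $u_n$ and $v_n$, bounds the last term by $Cl/h$. Finally, the integral of $H^2D_n$ over $\{0<w_n<1\}$ is at most $P_n$. Altogether,
$$\frac1{4l}\iint_{\{1<w_n<2l\}}H^2(u_n)D_n\le C\frac lh+CP_n .$$
We let $n\to\infty$, using Fatou's lemma, and then $h'\to\infty$. This gives \eqref{key} with $\epsilon(h)=C\pi([h/2,\infty))$.
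\end{proof}

\subsection{The zero set}
Proposition \ref{coin} says nothing about the region where $u$ and $v$ are both small. There a cut-off in $(x,t)$ is enough. For $z\in\U$ define
$$\Theta(z)=\limsup_{r\to0}r^{-N}\La(Q_r(z)),$$
and let
$$\La'=\La+|\Gamma[u]|+|\Gamma[-u]|+|\Gamma[v]|+|\Gamma[-v]|.$$
By Lemma \ref{kato}, $\La'$ is a Radon measure in $\U$.

We will use the Besicovitch covering theorem for nested boxes, see \cite[Chapter I]{Gu}.

{\it Fix $k>0$, and assign to each point $z$ of a bounded set a cylinder $Q^k_{r(z)}(z)$, with bounded radii. Then a countable subfamily covers the set, with overlap at most $C(N,p)$.}

The constant does not depend on $k$, as one sees by a dilation in time. The usual differentiation theorem for Radon measures therefore holds for the cylinders $Q_r(z)$.

\begin{Proposition}\label{zero}
Let $K\subset\{\Theta=\infty\}$ be compact, and let $\nu$ be the restriction of $\La'$ to $\U\setminus K$. After rescaling at any $Q_r^k(z)$ with $Q^k_{4r}(z)\subset\U$, we have
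$$\iint_{Q_2\cap\{|u|+|v|<b\}}G^p\le C\big(b^p+b\,\nu(Q_4)\big)\qquad\hbox{for }0<b\le1,$$
with $C=C(N,p,L)$.
\end{Proposition}

\begin{proof}
We start in the original variables, with any $b>0$. Put $y=T_b(u_+)$ and $A=a(\n u)\chi_{\{0<u<b\}}\in L^{p'}$. By Lemma \ref{kato},
$$\Sigma:=y_t-\Div A=\Gamma[u]-\Gamma[u-b]$$
is a Radon measure in $\U$, and $\Sigma\ge-\La'$.

{\it Claim.} $\Sigma$ does not charge $K$. Consequently $\Sigma\ge-\nu$.

Let $K'\subset K$ be compact and let $j$ be large. By the covering theorem, $K'$ is covered by cylinders $Q_{r_i}(z_i)$ of bounded overlap, with $z_i\in K'$ and $\La(Q_{r_i}(z_i))\ge jr_i^N$. Thus $\sum r_i^N\le CM/j$. Finitely many of the $Q_{2r_i}(z_i)$ cover $K'$. Let $\phi_j$ be the maximum of the corresponding cut-off functions between $Q_{2r_i}(z_i)$ and $Q_{4r_i}(z_i)$. Then
$$\|\partial_t\phi_j\|_{L^1}+\|\n\phi_j\|_{L^p}^p\le C\sum r_i^N\to0.$$
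Since $y$ is bounded and $A\in L^{p'}$, it follows that $\int\phi_j\,d\Sigma\to0$. On the other hand $0\le\phi_j\le1$, $\phi_j=1$ on $K'$, and the supports shrink to $K'$. Hence $\Sigma(K')=0$, and the claim is proved.

Now rescale. Mollify the inequality $y_t-\Div A\ge-\nu$ in $(x,t)$ and multiply it by $(b-y_\e)\phi^p\ge0$, where $y_\e$ is the mollification of $y$ and $\phi$ is a cut-off between $Q_2$ and $Q_3$. Letting $\e\to0$, we get
$$\iint A\cdot\n y\,\phi^p\le Cb^2+Cb\iint|\n y|^{p-1}\phi^{p-1}+b\,\nu(Q_4).$$
For $b\le1$, Young's inequality gives $\iint_{Q_2}|\n y|^p\le C(b^p+b\,\nu(Q_4))$. The same argument applies to $-u$, $v$ and $-v$.
\end{proof}

\section{The uniqueness result}
We can now state the main result.

\begin{Theorem}\label{main}
Assume \eqref{range} and $(A)$.
\begin{enumerate}
\item For every $\bar\mu\in\M$ there is exactly one reachable solution $u[\bar\mu]$. It satisfies \eqref{distr}.
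\item For all $\bar\mu,\bar\nu\in\M$ and a.e.\ $t\in(0,T)$,
$$\int_\Om\big(u[\bar\mu]-u[\bar\nu]\big)_+(x,t)\,dx\le(\bar\mu-\bar\nu)^+(\Om\times[0,t]).$$
\item If $\{\bar\mu_n\}$ is tight and $\bar\mu_n\to\bar\mu$ in $\mathcal D'(\U)$, then $u[\bar\mu_n]\to u[\bar\mu]$ in $L^1(\Om_T)$.
\end{enumerate}
\end{Theorem}

The following lemma selects the cylinders at which we will rescale.

\begin{Lemma}\label{select}
Let $K\subset\U$ be compact, with $\La(K)>0$. Suppose that $\gamma_s\ge c\La$ on $K$ for some $c>0$ and all $s$ in a finite set $\mathcal S$. Let $k_j\ge1$, and let $r_j(z)>0$ be given for $z\in K$. Assume that the cylinders $P_j(z)=Q^{k_j}_{8r_j(z)}(z)$ have diameter at most $d_j\to0$, and that
\begin{equation}\label{doub}
\La(P_j(z))\le C_2\,\La\big(Q^{k_j}_{r_j(z)}(z)\big).
\end{equation}
Let $\nu_j\ge0$ be measures with $\nu_j(K_j)\to0$, where $K_j$ is the closed $d_j$-neighborhood of $K$.

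Then there are points $z_j\in K$ such that, after rescaling at $Q^{k_j}_{r_j(z_j)}(z_j)$,
$$\lambda_j:=\La(Q_8)>0,\qquad\nu_j(Q_8)=o(\lambda_j),\qquad\liminf_{j\to\infty}\frac{\langle\gamma_{s/k_j},\varphi\rangle}{\lambda_j}>0\quad\hbox{for }s\in\mathcal S.$$
\end{Lemma}

\begin{proof}
We may assume that $c\le1$. Add to $\nu_j$ the restriction of $\La+\sum_{s\in\mathcal S}|\gamma_s|$ to $\U\setminus K$. We still have $\nu_j(K_j)\to0$. Cover $K$ by cylinders $P_j(z)$ of bounded overlap. Over this family, the sum of $\La(P_j(z))$ is at least $\La(K)$, and the sum of $\nu_j(P_j(z))$ is at most $C\nu_j(K_j)$. Hence one of the cylinders satisfies
$$\La(P_j(z_j))>0,\qquad\nu_j(P_j(z_j))\le\frac{C\nu_j(K_j)}{\La(K)}\,\La(P_j(z_j)).$$
Since $\gamma_s\ge c\La-\nu_j$ in $\U$, \eqref{doub} gives, after rescaling, $\langle\gamma_{s/k_j},\varphi\rangle\ge(c/C_2-o(1))\lambda_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
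Existence was obtained in Section 2. Let $u$ and $v$ be as in Section \ref{two}.

\textsc{Step 1. The sign of $\gamma_s$ in $\U$.}

By Lemma \ref{kato}, $\gamma_s^+\le\La$. Therefore, if $\gamma_s^+$ charges a Borel set, that set contains a compact set $K$ with $\La(K)>0$ on which $\gamma_s\ge c\La$ for some $c>0$. We distinguish three cases according to the value of $\Theta$.

{\bf (I) $\Theta=0$.} We prove that $\gamma_s^+(\{\Theta=0\})=0$ for all but countably many $s$. Since $\gamma_s^+\le\La$ and $\La$ is finite, it is enough to show that the restrictions of the measures $\gamma_s^+$ to $\{\Theta=0\}$ are mutually singular.

If this fails for $s_1\ne s_2$, there is a compact set $K\subset\{\Theta=0\}$ with $\La(K)>0$ on which both $\gamma_{s_1}\ge c\La$ and $\gamma_{s_2}\ge c\La$. By the differentiation theorem, $\liminf_{r\to0}r^{-N-p}\La(Q_r(z))>0$ for $\La$-a.e.\ $z$. We may assume that this holds on all of $K$. As $p<2$, each $z\in K$ then has arbitrarily small radii $r$ with
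$$\La(Q_{8r}(z))\le8^{N+2}\La(Q_r(z)).$$
By Corollary \ref{bmo}(2), we can choose such a radius $r=r_j(z)<1/j$ with
$$\mo(u,Q_{8r}(z))+\mo(v,Q_{8r}(z))+r^{-N}\La(Q_{8r}(z))<1/j .$$

Apply Lemma \ref{select} with $k_j=1$, $\nu_j=0$ and $\mathcal S=\{s_1,s_2\}$. Then $\lambda_j\to0$. Put $b=\min\{1,|s_1-s_2|/8\}$, and let $c_1,c_2$ realize the mean oscillations on $Q_8$. For each $j$, at least one $s\in\mathcal S$ satisfies $|c_1-c_2-s|\ge4b$. For this $s$ and large $j$, Lemma \ref{super} gives $\langle\gamma_s,\varphi\rangle\le C\lambda_j^{1+1/N}$. This contradicts Lemma \ref{select}.

{\bf (II) $0<\Theta<\infty$.} We prove that no $\gamma_s^+$ charges this set. Otherwise there are $c>0$ and a compact set $K$, with $\La(K)>0$, on which
$$\gamma_s\ge c\La,\qquad\Theta>c,\qquad\sup_{r>0}r^{-N}\La(Q_r(z))\le1/c .$$
Choose $r_j(z)<1/j$ with $\La(Q_{r_j(z)}(z))\ge c\,r_j(z)^N$. Then \eqref{doub} holds. The set $K$ has zero Lebesgue measure, because $\La(Q_r(z))=O(r^{N+p})$ at a.e.\ point. So we can apply Lemma \ref{select} with $k_j=1$ and $\nu_j=D\chi_{\{|w-s|<1\}}\,dx\,dt$.

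After rescaling we have $c\le\lambda_j\le8^N/c$. By Corollary \ref{bmo}(2), Lemma \ref{phase} applies with $C_1$ independent of $j$. Fix $\e\in(0,1)$ and let $\phi=\frac12+\frac1{2\e}T_\e(w-s)$. By \eqref{CS} and \eqref{Gb},
$$\iint_{Q_2}|\n\phi|\le C\e^{-1}\nu_j(Q_2)^{\frac12}\to0\quad\hbox{as }j\to\infty.$$
Thus $\limsup_j\langle\gamma_s,\varphi\rangle\le C\e^\kappa$ for every $\e$. This contradicts Lemma \ref{select}.

{\bf (III) $\Theta=\infty$.} Again we prove that no $\gamma_s^+$ charges this set. Otherwise there is a compact set $K\subset\{\Theta=\infty\}$, with $\La(K)>0$, on which $\gamma_s\ge c\La$. For large $k$ and $z\in K$ define
$$r(k,z)=\sup\{r>0:\ \La(Q^k_r(z))\ge\delta kr^N\}.$$
Since $\Theta(z)=\infty$, we have $0<r(k,z)\le(M/\delta k)^{1/N}$. Moreover
\begin{equation}\label{stop}
\La(Q^k_\rho(z))\le\delta k\rho^N\quad\hbox{for }\rho\ge r(k,z),\hbox{ with equality for }\rho=r(k,z).
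\end{equation}
As $k\to\infty$, the diameters of the cylinders $Q^k_{8r(k,z)}(z)$ tend to zero uniformly, because $2-p<p/N$. By \eqref{Rk}, also $8r(k,z)\le R_k$ for large $k$.

We now define two logarithmic cut-off functions. Put $e_j=2^{-8^j}4^{-j-1}$. Let $\omega_j$ be continuous, equal to $0$ on $(-\infty,4^{-j}]$, equal to $1$ on $[2^{-j},\infty)$, and an affine function of the logarithm in between. Define $\zeta_j$ in the same way, with endpoints $e_j$ and $4^{-j-1}$. Thus
$$|\omega_j'(r)|\le\frac C{j\,r},\qquad|\zeta_j'(r)|\le\frac C{8^j\,r}.$$
With $h=4^{-j-1}k$, consider the measure
$$\nu_{j,k}=k^{-1}\zeta_j'(w/k)^2\,D\,\chi_{\{|u|>h\}}\,dx\,dt .$$
Assume that $e_jk\ge2$, and split $(e_jk,h)$ into $8^j$ dyadic intervals $(l/2,l)$. By Proposition \ref{coin}, each of them contributes at most $C64^{-j}kl^{-2}(l^2/h+l\epsilon(h))$ to the mass of $\nu_{j,k}$. Therefore
$$\nu_{j,k}(\U)\le C8^{-j}\big(4^{j+1}+\epsilon(h)/e_j\big),$$
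and this is at most $C2^{-j}$ if $k$ is large, depending on $j$.

Let $\nu$ be as in Proposition \ref{zero}. Since $\nu(K)=0$, we can choose $k_j\to\infty$ so fast that Lemma \ref{select} applies with
$$r_j(z)=r(k_j,z),\qquad\nu_j=\nu_{j,k_j}+4^j\nu .$$
Condition \eqref{doub} follows from \eqref{stop}. From now on we work with the rescaled functions. By \eqref{stop}, $\delta\le\lambda_j\le8^N\delta$. By Corollary \ref{bmo}(1), Lemma \ref{phase} applies with $C_1$ independent of $j$. Since $\nu_j(Q_8)\to0$, we have
\begin{equation}\label{small}
\iint_{Q_2\cap\{|u|>4^{-j-1}\}}\zeta_j'(w)^2D\to0,\qquad\nu(Q_4)\le4^{-j}\quad\hbox{for large }j.
\end{equation}

{\it Claim.} The functions $\phi_j=\zeta_j(w)\,\omega_j(|u|+|v|)$ satisfy $\iint_{Q_2}|\n\phi_j|\to0$.

Both factors are bounded and belong to $L^1(-2^p,2^p;W^{1,1}(B_2))$. By Proposition \ref{zero} and \eqref{small},
$$\iint_{Q_2\cap\{|u|+|v|<b\}}G^p\le Cb^p\qquad\hbox{for }4^{-j}\le b\le1.$$
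Summing over $j$ dyadic intervals, we get
$$\iint_{Q_2}|\n\omega_j(|u|+|v|)|^p\le Cj^{1-p}\to0 .$$
Where $\omega_j(|u|+|v|)\zeta_j'(w)\ne0$, we have $2|u|\ge|u|+|v|-|w|\ge3\cdot4^{-j-1}$. Hence \eqref{CS}, \eqref{Gb} and \eqref{small} give
$$\iint_{Q_2}\omega_j(|u|+|v|)\,|\n\zeta_j(w)|\to0,$$
and the claim follows.

Note that $\phi_j=1$ on $\{w\ge2^{-j}\}$, that $\phi_j=0$ on $\{w\le0\}$, and that $s/k_j\to0$. So, for each fixed $\e$ and all large $j$, $\phi_j$ is admissible in Lemma \ref{phase} at the level $s/k_j$. It follows that $\langle\gamma_{s/k_j},\varphi\rangle\to0$. Since $\lambda_j\ge\delta$, this contradicts Lemma \ref{select}.

\medskip
\textsc{Step 2. Uniqueness.}

By Step 1, $\gamma_s\le0$ in $\U$ for all but countably many $s>0$. By Lemma \ref{kato} and \eqref{bdry}, the same inequality holds in $\R^N\times(-\infty,T)$. Testing it with functions that depend only on $t$ near $\overline\Om$, we see that $\int_\Om(w-s)_+\,dx$ is nonincreasing in $t$. This integral vanishes for $t<0$, so $w\le s$ a.e. Letting $s\to0$ gives $u\le v$. Exchanging $u$ and $v$, we obtain (1).

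\medskip
\textsc{Step 3. Contraction and stability.}

By (1) and Proposition \ref{comp}, if $\{f_n\}\subset L^\infty(\Om_T)$ is tight and $f_n\to\bar\mu$ in $\mathcal D'(\U)$, then
\begin{equation}\label{conv}
S(f_n)\to u[\bar\mu]\quad\hbox{in }L^1(\Om_T).
\end{equation}
For (2), let $f_n$ and $g_n$ be regularizations of $\bar\mu$ and $\bar\nu$ of size $1/n$, built with the same cut-off and the same kernel. Testing with $\e^{-1}T_\e((S(f_n)-S(g_n))_+)$ and letting $\e\to0$, we get
$$\int_\Om(S(f_n)-S(g_n))_+(x,t)\,dx\le\int_0^t\!\!\int_\Om(f_n-g_n)_+\le(\bar\mu-\bar\nu)^+(\Om\times[0,t]).$$
Now apply \eqref{conv}. For (3), use \eqref{conv} to choose a regularization $f_n$ of $\bar\mu_n$, of size at most $1/n$, with $\|S(f_n)-u[\bar\mu_n]\|_{L^1}\le1/n$. Then apply \eqref{conv} to $\{f_n\}$.
\end{proof}

\begin{remark}\label{rem}
For $p=2$ the theorem follows from the classical duality argument. In that case $w_n$ solves a linear uniformly parabolic equation, and the solutions of the adjoint problems are uniformly bounded and locally equicontinuous.

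For $p>2$ our proof does not work. The quantity $D$ degenerates where $G$ is small, and \eqref{CS} no longer provides a separating function. We leave this range open.
\end{remark}

\section{Application to renormalized solutions}
We first show that more general approximations lead to the same solution.

\begin{Proposition}\label{flex}
Let $y_n\in V$ satisfy
$$\partial_ty_n-\Div a(\n y_n)=\nu_n+\Div R_n\quad\hbox{in }\mathcal D'(\U),$$
where $\{\nu_n\}\subset\M$ is tight, $\nu_n\to\bar\mu$ in $\mathcal D'(\U)$, and the fields $R_n\in L^{p'}(\Om_T)^N$ satisfy
$$\mathcal N_n:=\iint_{\Om_T}\big(|R_n|^{p'}+|R_n|^2|\n y_n|^{2-p}\big)\to0 .$$
Then $y_n\to u[\bar\mu]$ in $L^1(\Om_T)$.
\end{Proposition}

The choice $R_n=0$, $\nu_n=f_n+u_{0n}\otimes\delta_{t=0}$ covers the usual approximation of $\mu$ and $u_0$ by bounded functions.

\begin{proof}
Fix $n$ and omit it from the notation. Denote by a superscript $\e$ the convolution in time with a smooth kernel supported in $(0,\e)$. Then $y^\e\in V$, $y^\e_t\in V'$, $y^\e(0)=0$, and
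$$y^\e_t-\Div a(\n y^\e)=\nu^\e+\Div\big(R^\e+(a(\n y))^\e-a(\n y^\e)\big).$$
As $\e\to0$, $y^\e\to y$ in $V$ and the field on the right tends to $R$ in $L^{p'}$. The equation shows that $\nu^\e\in V'$, say $\nu^\e=\Div F$ with $F\in L^{p'}$. By Hardy's inequality,
$$(1-\eta_d)\nu^\e=\Div((1-\eta_d)F)+F\cdot\n\eta_d\to0\quad\hbox{in }V'\hbox{ as }d\to0 .$$
After mollifying $\eta_d\nu^\e$ in space, we find a regularization $f$ of $\nu$, of size $\e$, such that
$$y^\e_t-\Div a(\n y^\e)=f+\Div\tilde R,\qquad\tilde R\to R\hbox{ in }L^{p'}\hbox{ as }\e\to0.$$

Distinguishing whether $|\xi-\xi'|\le|\xi|$ or not, we get from $(A)$ and Young's inequality that
$$|\tilde R||\xi-\xi'|\le(a(\xi)-a(\xi'))\cdot(\xi-\xi')+C\big(|\tilde R|^{p'}+|\tilde R|^2|\xi|^{2-p}\big).$$
We test the difference of the equations of $y^\e$ and $S(f)$ with $y^\e-S(f)$, and use $\frac2{p'}+\frac{2-p}p=1$. This gives
$$\limsup_{\e\to0}\|y^\e-S(f)\|^2_{L^\infty(0,T;L^2(\Om))}\le C\mathcal N.$$
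Thus there are regularizations $f_n$ of $\nu_n$, of size at most $1/n$, with $y_n-S(f_n)\to0$ in $L^1$. The result follows from \eqref{conv}.
\end{proof}

We now recall the notion introduced in \cite{Pe}, in the form given in \cite[Section 2]{BVN}. There $p>2-\frac1{N+1}$, $u_0\in L^1(\Om)$ and $\mu=\mu_0+\mu_s$, where $\mu_s$ is concentrated on a set of zero parabolic $p$-capacity and $\mu_0$ does not charge such sets. One fixes a decomposition
$$\mu_0=f-\Div g+h_t\quad\hbox{in }\mathcal D'(\U),\qquad f\in L^1(\Om_T),\quad g\in L^{p'}(\Om_T)^N,\quad h\in V,$$
as provided by \cite{DPP}. If $u$ is a renormalized solution, then $U=u-h$ belongs to $L^1(0,T;W^{1,1}_0(\Om))$, and $T_k(U)\in V$ for all $k$. For every $F\in W^{2,\infty}(\R)$ with $F(0)=0$ and $F'$ compactly supported, one has in $\mathcal D'(\U)$
\begin{multline}\label{ren1}
F(U)_t-\Div\big(F'(U)(a(\n u)-g)\big)+F''(U)(a(\n u)-g)\cdot\n U\\
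=F'(U)f+F(u_0)\otimes\delta_{t=0}.
\end{multline}
Finally,
\begin{equation}\label{ren2}
\lim_{n\to\infty}\frac1n\iint_{\{n\le\pm U<2n\}}\phi\,a(\n u)\cdot\n U=\int\phi\,d\mu_s^\pm\qquad\hbox{for all }\phi\in C(\overline{\Om_T}).
\end{equation}
These are the only properties that we use. They imply that $u$ satisfies \eqref{distr}.

\begin{Theorem}\label{renorm}
Assume $(A)$ and $2-\frac1{N+1}<p<2$. For every finite signed Radon measure $\mu$ on $\Om_T$ and every $u_0\in L^1(\Om)$, problem \eqref{P} has exactly one renormalized solution. It coincides with $u[\bar\mu]$. In particular, it does not depend on the decomposition of $\mu_0$.
\end{Theorem}

\begin{proof}
Existence is proved in \cite{Pe} and \cite{BVN}. Let $u$ be a renormalized solution, and put
$$e_0=|\n h|^p+|g|^{p'}\in L^1(\Om_T),\qquad e=|\n U|^p+e_0.$$
By $(A)$ and Young's inequality, $e\le C\,a(\n u)\cdot\n U+C'e_0$. Hence \eqref{ren2} shows that the sequence $n^{-1}e\chi_{\{n\le|U|<2n\}}$ is tight. So there is a weight $\varrho(x)\ge1$, tending to infinity at $\partial\Om$, such that
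$$\iint_{\{n\le|U|<2n\}}\varrho\,e\le Cn\qquad\hbox{for all }n.$$
The monotone function $k\mapsto\iint_{\{n\le|U|<k\}}\varrho\,e$ has derivative at most $C$ at some $k_n\in(n,2n)$. Therefore we can choose $\e_n\in(0,1/n)$ such that
\begin{equation}\label{thin}
\frac1{\e_n}\iint_{\{k_n<|U|<k_n+\e_n\}}\varrho\,e\le C+1 .
\end{equation}

Let $F_n(0)=0$, and let $F_n'$ be even, equal to $1$ on $[0,k_n]$, equal to $0$ on $[k_n+\e_n,\infty)$, and affine in between. By \eqref{ren1}, the function $y_n=F_n(U)+h\in V$ satisfies the equation in Proposition \ref{flex} with
\begin{align*}
\nu_n&=\mu_0+(F_n'(U)-1)f-F_n''(U)(a(\n u)-g)\cdot\n U+F_n(u_0)\otimes\delta_{t=0},\\
R_n&=F_n'(U)a(\n u)+(1-F_n'(U))g-a(\n y_n).
\end{align*}
By \eqref{thin}, $\{\nu_n\}$ is tight. The field $R_n$ vanishes on $\{|U|\le k_n\}$, and
$$\iint_{\{|U|>k_n\}}\big(|R_n|^{p'}+|\n y_n|^p\big)\le C\e_n+C\iint_{\{|U|>k_n\}}e_0\to0 .$$
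Thus $\mathcal N_n\to0$. By dominated convergence, $y_n\to u$ and $a(\n y_n)\to a(\n u)$ in $L^1$. Since $u$ satisfies \eqref{distr}, it follows that $\nu_n\to\bar\mu$ in $\mathcal D'(\U)$. Proposition \ref{flex} now gives $u=u[\bar\mu]$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{APW} B. Abdellaoui, I. Peral, M. Walias, {\it Some existence and regularity results for porous media and fast diffusion equations with a gradient term}, arXiv preprint, October 2012.
\bibitem{BVN} M.-F. Bidaut-V\'eron, Q.-H. Nguyen, {\it Stability properties for quasilinear parabolic equations with measure data}, J. Eur. Math. Soc. 17 (2015); arXiv:1409.1518.
\bibitem{BM} D. Blanchard, F. Murat, {\it Renormalised solutions of nonlinear parabolic problems with $L^1$ data: existence and uniqueness}, Proc. Roy. Soc. Edinburgh Sect. A 127 (1997).
\bibitem{BDGO} L. Boccardo, A. Dall'Aglio, T. Gallou\"et, L. Orsina, {\it Nonlinear parabolic equations with measure data}, J. Funct. Anal. 147 (1997).
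\bibitem{BG} L. Boccardo, T. Gallou\"et, {\it Non-linear elliptic and parabolic equations involving measure data}, J. Funct. Anal. 87 (1989).
\bibitem{BP} H. Brezis, A. C. Ponce, {\it Kato's inequality when $\Delta u$ is a measure}, C. R. Math. Acad. Sci. Paris 338 (2004).
\bibitem{BBS} M. Bul\'{\i}\v{c}ek, J. Burczak, S. Schwarzacher, {\it Well posedness of nonlinear parabolic systems beyond duality}, arXiv:1810.05061.
\bibitem{DM} G. Dal Maso, A. Malusa, {\it Some properties of reachable solutions of nonlinear elliptic equations with measure data}, Ann. Scuola Norm. Sup. Pisa 25 (1997).
\bibitem{DMOP} G. Dal Maso, F. Murat, L. Orsina, A. Prignet, {\it Renormalized solutions of elliptic equations with general measure data}, Ann. Scuola Norm. Sup. Pisa 28 (1999).
\bibitem{Da} A. Dall'Aglio, {\it Approximated solutions of equations with $L^1$ data. Application to the $H$-convergence of quasi-linear parabolic equations}, Ann. Mat. Pura Appl. 170 (1996).
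\bibitem{DiB} E. DiBenedetto, {\it Degenerate Parabolic Equations}, Springer, 1993.
\bibitem{DH} E. DiBenedetto, M. A. Herrero, {\it Non-negative solutions of the evolution $p$-Laplacian equation. Initial traces and Cauchy problem when $1<p<2$}, Arch. Rational Mech. Anal. 111 (1990).
\bibitem{DPP} J. Droniou, A. Porretta, A. Prignet, {\it Parabolic capacity and soft measures for nonlinear equations}, Potential Anal. 19 (2003).
\bibitem{Gu} M. de Guzm\'an, {\it Differentiation of Integrals in $\R^n$}, Lecture Notes in Math. 481, Springer, 1975.
\bibitem{KV} S. Kamin, J. L. V\'azquez, {\it Fundamental solutions and asymptotic behaviour for the $p$-Laplacian equation}, Rev. Mat. Iberoamericana 4 (1988).
\bibitem{KM} T. Kilpel\"ainen, J. Mal\'y, {\it The Wiener test and potential estimates for quasilinear elliptic equations}, Acta Math. 172 (1994).
\bibitem{Li} J.-L. Lions, {\it Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires}, Dunod, 1969.
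\bibitem{Mo} J. Moser, {\it A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. 17 (1964).
\bibitem{Pe} F. Petitta, {\it Renormalized solutions of nonlinear parabolic equations with general measure data}, Ann. Mat. Pura Appl. 187 (2008); arXiv:1409.5575.
\bibitem{PPP} F. Petitta, A. C. Ponce, A. Porretta, {\it Diffuse measures and nonlinear parabolic equations}, J. Evol. Equ. 11 (2011).
\bibitem{Pi} M. Pierre, {\it Uniqueness of the solutions of $u_t-\Delta\varphi(u)=0$ with initial datum a measure}, Nonlinear Anal. 6 (1982).
\bibitem{Pr} A. Prignet, {\it Existence and uniqueness of ``entropy'' solutions of parabolic problems with $L^1$ data}, Nonlinear Anal. 28 (1997).
\bibitem{Si} J. Simon, {\it Compact sets in the space $L^p(0,T;B)$}, Ann. Mat. Pura Appl. 146 (1987).
\end{thebibliography}

\end{document}
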